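\documentclass[letterpaper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Var}{\mathbf{Var}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fold}{\mathsf{Fold}}
\newcommand{\cs}{\mathsf{CountSketch}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\Tmax}{T_{\max}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Moment Estimation in Data Streams\\ in Constant Time and Optimal Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every fixed $0<p<2$, we show how to $(1\pm\eps)$-approximate the $p$th frequency moment of a turnstile stream in optimal space, with $O(1)$ worst-case update time and $O(1)$ worst-case reporting time. The space-optimal algorithm of [Kane-Nelson-Porat-Woodruff, STOC 2011] takes $O(\log^2(1/\eps)\log\log(1/\eps))$ time per update and $\tilde O(\eps^{-2})$ time per report. For $m$ updates of magnitude at most $M$ to $n$ coordinates, our algorithm uses $O(\eps^{-2}\log(2+\eps^2mM)+\log\log n)$ bits. We show that this is tight for every $\eps\ge1/\sqrt{\min\{n,m\}}$.
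\end{abstract}

\section{Introduction}

In the turnstile model, a vector $x\in\Z^n$ is initially zero and receives $m$ updates $(i,v)$. Each adds an integer $v$ with $|v|\le M$ to $x_i$. The moment estimation problem, introduced in \cite{AMS}, asks for a $(1\pm\eps)$-approximation to $F_p=\sum_i|x_i|^p$, with probability at least $2/3$. Logarithmic space is possible when $p\le2$. An algorithm in this range has two further costs: its \emph{update time}, paid for every element of the stream, and its \emph{reporting time}, paid for every estimate.

Optimal space is compatible with constant update time for $F_2$ \cite{CCF,TZ} and for counting distinct elements \cite{KNW0}. For the moments in between, including $F_1$, neither such an algorithm nor an obstruction was known; see the discussion in \cite{LNN}.

\begin{figure}[ht]
\centering\small
\begin{tabular}{|llll|}
\hline
Paper & Space & Update time & Range\\ \hline
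\cite{CCF,TZ} & $O(\eps^{-2}\log(mM))$ & $O(1)$ & $p=2$\\
\cite{KNW} & $O(\eps^{-2}\log(mM))$ & $\tilde O(\eps^{-2})$ & $0<p<2$\\
\cite{KNPW} & $O(\eps^{-2}\log(mM))$ & $O(\log^2(1/\eps)\log\log(1/\eps))$ & $0<p<2$\\
\cite{KPTW} & $O(\eps^{-2}\log n)$ & $O(\log n)$ & $0<p<2$, $\eps\le n^{-\Omega(1)}$\\
this work & $O(\eps^{-2}\log(2+\eps^2mM))$ & $O(1)$ & $0<p<2$\\ \hline
\end{tabular}
\caption{Turnstile algorithms for $F_p$. Space is in bits, omitting an additive $O(\log\log n)$. The bounds of \cite{KPTW} assume $m,M\le n^{O(1)}$.}\label{fig}
\end{figure}

\noindent\textbf{Our Contribution:} For each fixed $0<p<2$ and all $0<\eps<1/2$, we estimate $F_p$ in
\[O(\eps^{-2}\log(2+\eps^2mM)+\log\log n)\]
bits, with constant worst-case update and reporting times (Theorem~\ref{thm:main}). No random oracle is assumed. The space bound is tight whenever $\min\{n,m\}\ge\eps^{-2}$ (Theorem~\ref{thm:lb}), so in that whole range one algorithm is optimal in all three resources.

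\subsection{Previous Work}

Figure~\ref{fig} lists the closest results. Indyk \cite{Indyk} handled $0<p<2$ using stable distributions, and Kane, Nelson and Woodruff \cite{KNW} brought the space down to $O(\eps^{-2}\log(mM)+\log\log n)$. Fast updates at the price of extra space were obtained in \cite{NW,Ganguly,AKO}. Kane, Nelson, Porat and Woodruff \cite{KNPW} achieved the space of \cite{KNW} with update time $O(\log^2(1/\eps)\log\log(1/\eps))$ and reporting time $O(\eps^{-2}\log^2(1/\eps)\log\log(1/\eps))$. They find the heavy hitters and estimate the heavy and light coordinates separately. The only later improvement of this update time that we know of is by Kacham, Pagh, Thorup and Woodruff \cite{KPTW}, who obtain $O(\log n)$ for polynomially small $\eps$.

The lower bound of \cite{KNW} is $\Omega(\min\{n,m,\eps^{-2}\log(\eps^2mM)\}+\log\log(nmM))$. As noted in \cite{KNPW}, it leaves a gap when $\eps$ is close to $1/\sqrt{\min\{n,m\}}$. Braverman and Zamir \cite{BZ} found the tight bound $\Theta(\eps^{-2}\log(\eps^2m))$ for $F_2$ in insertion-only streams. Larsen, Nelson and Nguy\~{\^e}n \cite{LNN} proved superconstant time lower bounds for nonadaptive algorithms with very small failure probability. These do not apply at failure probability $1/3$.

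\subsection{Overview of our approach}

We never look for heavy hitters. Put
\[a(\theta)=1-\cos\theta,\qquad \psi(v)=\sum_ia(v_i),\qquad d\mu(t)=t^{-1-p}\,dt,\qquad K_p=\int_0^\infty a\,d\mu .\]
For $0<p<2$ the constant $K_p$ is finite, and a change of variables gives the classical identity
\begin{equation}\label{eq:id}
K_pF_p=\int_0^\infty\psi(tx)\,d\mu(t).
\end{equation}
Wang \cite{Wang} and Pettie and Wang \cite{PW} built sketches on such representations, using logarithmically many sampling levels and a random oracle. We cut the integral at a frequency $T$ and use one table of $s=\Theta(\eps^{-2})$ counters for each part.

\emph{Low frequencies.} Let $Y$ be a single row of $\cs$ \cite{CCF}. We show that $\psi(tY)/s$ is close to $1-e^{-\psi(tx)/s}$, with \emph{relative} error $O(1/\sqrt s)$, for each $t$ with $\psi(tx)\le s$. The error remains relative even when $\psi(tx)$ is tiny, because every coordinate enters the table exactly once. It can therefore be integrated against the singular measure $\mu$. Inverting the exponential, as in the log-cosine estimators of \cite{KNW,GK}, then removes the bias caused by collisions. The hash function we need is a two-level one in the style of \cite{DM}, and it takes constant time to evaluate.

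\emph{High frequencies.} We multiply $x_i$ by $2^{J_i}$, where $J_i$ is geometric, and sketch the result in the same way. This moves all octaves above $T$ into $[T,2T]$, each with the correct weight. Scaling by heavy-tailed multipliers is familiar from precision sampling \cite{AKO}.

\emph{Reporting.} We expand the logarithm as a power series and estimate its $k$th term from about $s2^{-k}$ random $k$-tuples of counters. An update affects $O(1)$ tuples on average, and a queue turns this into a worst-case bound. Although $F_p$ can change enormously in one step, we choose $T$ using the capped sum $\sum_i\min\{1,|Tx_i|^p\}$, which changes by at most $1$. Thus $T$ stays usable for $\Omega(s)$ updates, which is long enough to prepare its replacement.

\subsection{Notation}

Constants may depend on $p$, and $C$ denotes a constant that may change between occurrences. Logarithms are base $2$ unless written $\ln$. The stream and the time of the query are fixed independently of the algorithm's coins.

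Time is measured on a word RAM with multiplication, division and words of $\Omega(\log(nmM/\eps))$ bits. Hash functions and lookup tables are prepared before the stream, from sufficiently many bits of $p$, and count towards the space. The $O(1)$ scratch registers used within a single operation do not.

Let $s=\Theta(\eps^{-2})$ be a prime, with a sufficiently large implied constant, and let $w=\lceil\log(mMs)\rceil$. For $q>0$ write $\Gamma_q(v)=\sum_i\min\{1,|v_i|^q\}$, so that $\Gamma_2\le\Gamma_p$. Random signs are unbiased, and separately introduced random objects are independent. We use
\begin{gather}
a(\alpha+\beta)=a(\alpha)+a(\beta)-a(\alpha)a(\beta)+\sin\alpha\sin\beta,\label{eq:add}\\
a(t\theta)\le2\min\{1,(T\theta)^2\}\quad\text{for }0\le t\le2T,\label{eq:cap}
\end{gather}
as well as $a^2\le2a$, $\sin^2\le2a$, $a(\theta)\le\theta^2/2$, and $\theta^2\le5a(\theta)$ for $|\theta|\le\pi$.

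\subsection{Organization}

Sections~\ref{sec:low} and~\ref{sec:high} estimate the two parts of \eqref{eq:id}. Section~\ref{sec:maint} maintains the estimate under updates, and Section~\ref{sec:final} assembles the algorithm. The appendix treats finite precision, compact counters and the lower bound.

\section{Estimating the contribution from low frequencies}\label{sec:low}

\subsection{The $\fold$ data structure}

Let $R=\lceil\sqrt s\rceil$. Choose a pairwise independent uniform hash function $h:[n]\to[R]\times\F_s$ and $4$-wise independent signs $\sigma_i$. For $v\in\R^n$, these define an array
\[y_{c,j}=\sum_{i:\,h(i)=(c,j)}\sigma_iv_i\]
with rows $y_1,\dots,y_R$. This array is never stored. Independently for each row $c$, choose a uniformly random affine permutation $\pi_c$ of $\F_s$ and pairwise independent signs $(\sigma_{c,j})_{j\in\F_s}$. The $\fold$ sketch of $v$ is the vector $Sv$ given by
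\[(Sv)_b=\sum_{(c,j):\,\pi_c(j)=b}\sigma_{c,j}\,y_{c,j},\qquad b\in\F_s .\]
Each column of $S$ has a single nonzero entry, equal to $\pm1$. We call the indices $b$ \emph{buckets}.

\begin{lemma}\label{lem:signs}
For pairwise independent signs, $\E\min\{1,(\sum_i\sigma_iv_i)^2\}\le\Gamma_2(v)$. Moreover, $\E\,\Gamma_2(Sv)\le\Gamma_2(v)$ and $\E\|Sv\|_p^p\le\|v\|_p^p$.
\end{lemma}
\begin{proof}
The first claim is trivial if some $|v_i|\ge1$, and otherwise follows from the second moment. Also $\E|\sum\sigma_iv_i|^p\le\|v\|_2^p\le\|v\|_p^p$. Apply these two bounds in each bucket, conditioning on everything except the $\sigma_i$.
\end{proof}

\begin{lemma}\label{lem:one}
Writing $\psi=\psi(v)$, we have $\E\psi(y)=O(\psi)$,
\[\E|\psi(y)-\psi|=O\Big(\frac{\psi}{\sqrt{Rs}}+\frac{\psi^2}{Rs}\Big),\qquad\text{and}\qquad\E\sum_c\psi(y_c)^2=O\Big(\psi+\frac{\psi^2}R\Big).\]
\end{lemma}
\begin{proof}
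Reducing $v$ modulo $2\pi$ changes none of these quantities. So assume $|v_i|\le\pi$, whence $\|v\|_2^2\le5\psi$. The first claim follows from $\E\psi(y)\le\|v\|_2^2/2$.

Fix $h$ and a nonempty cell $(c,j)$. Let $*$ index an entry of largest magnitude in the cell. With sums taken over the cell, put
\[X=\sum_{i\ne*}\sigma_iv_i,\qquad V=\sum_{i\ne*}v_i^2,\qquad Q=\sigma_*\sin(v_*)X+\frac{X^2-V}2 .\]
By \eqref{eq:add}, the remainder $r=a(y_{c,j})-\sum_ia(v_i)-Q$ equals
\[\Big(a(X)-\frac{X^2}2\Big)+\Big(\frac V2-\sum_{i\ne*}a(v_i)\Big)-a(v_*)a(X)+\sigma_*\sin(v_*)(\sin X-X).\]
Taylor's theorem gives $|r|\le X^4/24+V^2/24+v_*^2X^2/4+|v_*||X|^3/6$. Now use $2|v_*||X|^3\le v_*^2X^2+X^4$ and $\E X^4\le3V^2$. Since $v_*$ is a largest entry, we get
\[\E_\sigma|r|\le V^2+v_*^2V\le2\sum_{i<i'}v_i^2v_{i'}^2 .\]

Let $P$ be the sum of $v_i^2v_{i'}^2$ over all pairs $i<i'$ with $h(i)=h(i')$. The sum of $Q$ over all cells is a linear combination of the products $\sigma_i\sigma_{i'}$ for these pairs, with coefficients at most $|v_iv_{i'}|$ in magnitude. By $4$-wise independence its second moment is at most $P$. Hence $\E_\sigma|\psi(y)-\psi|\le\sqrt P+2P$. The second claim follows because $\E_hP=O(\psi^2/(Rs))$.

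Finally, let $V_c$ be the sum of $v_i^2$ over the indices hashed to row $c$. We have $\psi(y_c)\le\frac12\sum_jy_{c,j}^2$. Minkowski's inequality and the fourth moment bound give $\E_\sigma\psi(y_c)^2\le V_c^2$. Furthermore $\E_h\sum_cV_c^2\le\|v\|_4^4+\|v\|_2^4/R=O(\psi+\psi^2/R)$.
\end{proof}

\begin{lemma}\label{lem:two}
Condition on $y$, and put $\lambda_c=\psi(y_c)/s\in[0,2]$. Then
\[\E\,\psi(Sv)/s=1-\prod_c(1-\lambda_c),\qquad \Var\,\psi(Sv)=O(\psi(y)^2/s).\]
\end{lemma}
\begin{proof}
Each row contributes to a fixed bucket a uniformly chosen entry with a random sign. This contribution has characteristic function $1-\lambda_c$ at the point $1$. The rows are independent, which gives the mean.

For the variance, fix the randomness of all rows except $c$, and let $W$ be their total contribution. By \eqref{eq:add},
\[\psi(Sv)=\psi(W)+\psi(y_c)-\sum_ja(W_{\pi_c(j)})\,a(y_{c,j})+\sum_j\sigma_{c,j}\sin(W_{\pi_c(j)})\sin(y_{c,j}).\]
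The first two terms are constant. The permutation $\pi_c$ sends each pair of distinct points to a uniform pair of distinct points. So for any vectors $A,B$ with means $\bar A,\bar B$,
\[\Var\sum_jA_{\pi_c(j)}B_j=\frac1{s-1}\sum_b(A_b-\bar A)^2\sum_j(B_j-\bar B)^2 .\]
The third term thus has variance at most $4\psi(W)\psi(y_c)/(s-1)$. The fourth has second moment at most $4\psi(W)\psi(y_c)/s$.

Since $|1-\lambda_{c'}|\le1$ for all $c'$, telescoping the formula for the mean gives $\E\psi(W)\le\psi(y)$. The Efron--Stein inequality bounds the variance of a function of independent variables by the sum of its expected conditional variances in each variable. Applied to the rows, it gives $\Var\,\psi(Sv)=O(\sum_c\psi(y)\psi(y_c)/s)$.
\end{proof}

\begin{theorem}\label{thm:fold}
For every $v\in\R^n$, with $\lambda=\psi(v)/s$,
\[\E\big|\psi(Sv)/s-(1-e^{-\lambda})\big|=O\big((\lambda+\lambda^2)/\sqrt s\big).\]
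\end{theorem}
\begin{proof}
Let $\lambda'=\sum_c\lambda_c$. Telescoping gives $|\prod_c(1-\lambda_c)-e^{-\lambda'}|\le\frac12\sum_c\lambda_c^2$. By Lemma~\ref{lem:two}, the expectation conditioned on $y$ is at most
\[C\lambda'/\sqrt s+\tfrac12\sum_c\lambda_c^2+|\lambda'-\lambda|.\]
By Lemma~\ref{lem:one}, the three terms have expectations $O(\lambda/\sqrt s)$, $O(\lambda/s+\lambda^2/R)$ and $O(\lambda/\sqrt{Rs}+\lambda^2/R)$.
\end{proof}

\subsection{The estimator}

For a vector $u$ with $\psi(u)<s$, define $D(u)=-s\ln(1-\psi(u)/s)$. The function $\ln(1-\cdot)$ is $2$-Lipschitz on $[0,1/2]$. Hence Theorem~\ref{thm:fold} shows that, if $\psi(v)\le s/50$,
\begin{equation}\label{eq:D}
\E\big[\one_{\psi(Sv)\le s/50}\cdot|D(Sv)-\psi(v)|\big]=O(\psi(v)/\sqrt s).
\end{equation}
Let $Y=Sx$. Let $\gamma>0$ be a constant small enough for Theorems~\ref{thm:low} and~\ref{thm:high}. In both theorems, $T>0$ is a fixed number satisfying
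\begin{equation}\label{eq:T}
\Gamma_p(Tx)\le2\gamma s .
\end{equation}

\medskip\noindent\textbf{Event $\mathcal E$.} Both $\Gamma_2(Tx)$ and $\Gamma_2(TY)$ are at most $s/100$.

\begin{theorem}\label{thm:low}
With probability at least $0.98$, the event $\mathcal E$ holds and
\[\int_0^TD(tY)\,d\mu(t)=\int_0^T\psi(tx)\,d\mu(t)\pm O(F_p/\sqrt s).\]
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:signs} and Markov's inequality, $\Pr[\mathcal E]\ge0.99$. On $\mathcal E$, \eqref{eq:cap} gives $\psi(tx),\psi(tY)\le s/50$ for all $t\le T$ simultaneously. Integrating \eqref{eq:D} with $v=tx$ and using \eqref{eq:id},
\[\E\Big[\one_{\mathcal E}\int_0^T|D(tY)-\psi(tx)|\,d\mu(t)\Big]=O(F_p/\sqrt s).\]
Apply Markov's inequality once more.
\end{proof}

\section{Estimating the contribution from high frequencies}\label{sec:high}

Put $\kappa=1/(1-2^{-p})$. Let $J_1,\dots,J_n$ be pairwise independent nonnegative integers with
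\begin{equation}\label{eq:J}
\Pr[J_i=j]=(1\pm O(1/s))\,\kappa^{-1}2^{-pj}.
\end{equation}
Summing geometric series, and using $p<2$, we have for every real $\theta$
\begin{equation}\label{eq:Jtail}
\Pr[2^{J_i}|\theta|\ge1]=\Omega(\min\{1,|\theta|^p\}),\qquad \E\min\{1,(2^{J_i}\theta)^2\}=O(\min\{1,|\theta|^p\}).
\end{equation}
Define $z_i=2^{J_i}x_i$ and $Z=Sz$.

\medskip\noindent\textbf{Event $\mathcal F$.} Both $\Gamma_2(Tz)$ and $\Gamma_2(TZ)$ are at most $s/100$.

\begin{theorem}\label{thm:high}
With probability at least $0.98$, the event $\mathcal F$ holds and
\[\kappa\int_T^{2T}D(tZ)\,d\mu(t)=\int_T^\infty\psi(tx)\,d\mu(t)\pm O(\sqrt s\,T^{-p}+F_p/s).\]
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:signs}, \eqref{eq:T} and \eqref{eq:Jtail}, we have $\E\,\Gamma_2(TZ)\le\E\,\Gamma_2(Tz)=O(\gamma s)$. Thus $\Pr[\mathcal F]\ge0.99$.

Let $t\in[T,2T]$. Conditioning on the $J_i$ and using \eqref{eq:cap} and \eqref{eq:D} gives $\E[\one_{\mathcal F}|D(tZ)-\psi(tz)|]=O(\sqrt s)$. Pairwise independence gives $\Var\,\psi(tz)\le2\E\psi(tz)=O(s)$. Since $\mu([T,2T])=O(T^{-p})$, it follows that
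\[\E\Big[\one_{\mathcal F}\int_T^{2T}|D(tZ)-\E\psi(tz)|\,d\mu(t)\Big]=O(\sqrt s\,T^{-p}).\]
Finally,
\[\kappa\int_T^{2T}\E\psi(tz)\,d\mu=(1\pm O(1/s))\sum_{j\ge0}2^{-pj}\int_T^{2T}\psi(2^jtx)\,d\mu(t),\]
and the $j$th summand equals $\int_{2^jT}^{2^{j+1}T}\psi(tx)\,d\mu(t)$. Markov's inequality finishes the proof.
\end{proof}

Our target estimator for $K_pF_p$ is therefore
\[\Phi=\int_0^TD(tY)\,d\mu(t)+\kappa\int_T^{2T}D(tZ)\,d\mu(t).\]
Its error is $O(F_p/\sqrt s)$ provided that \eqref{eq:T} holds and $T^pF_p=\Omega(s)$. We next show how to find such a $T$, even from an outdated vector. Let $\Tmax$ be the least power of two with $\Tmax^p\ge s$.

\begin{lemma}\label{lem:scale}
There are a constant $\eta>0$ and a linear sketch with $O(1)$ counters with the following property. From the sketch of $x'\in\Z^n$ one computes, in $O(1)$ time, a power of two $T\le\Tmax$. With probability at least $0.99$, every nonzero $x\in\Z^n$ that differs from $x'$ in at most $\eta s$ coordinates satisfies \eqref{eq:T} and $T^pF_p(x)\ge\eta s$.
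\end{lemma}
\begin{proof}
A counter stores $W=\sum_i\sigma_i\delta_i2^{J_i}x'_i$, using fresh randomness. The signs are $4$-wise independent, the $J_i$ are as above, and the $\delta_i$ are pairwise independent bits of mean $1/(\gamma s)$. Write $G(t)=\Gamma_p(tx')$, which is continuous and nondecreasing, with $G(0)=0$. Lemma~\ref{lem:signs} and \eqref{eq:Jtail} give
\begin{equation}\label{eq:up}
\Pr[t|W|\ge1]\le C\,G(t)/(\gamma s).
\end{equation}
Conversely, suppose $G(t)=\gamma s$. The number $X$ of indices with $t\delta_i2^{J_i}|x_i'|\ge1$ has mean $\Omega(1)$ and variance at most its mean. So $\Pr[X>0]=\Omega(1)$. Given $X>0$, the Paley--Zygmund inequality over the signs gives $t^2W^2\ge1/2$ with probability at least $1/12$. Thus $\Pr[t|W|\ge1/2]=\Omega(1)$.

Keep $r$ independent counters, for a large constant $r$, and let $W^*$ be their largest absolute value. Let $T$ be the largest power of two that is at most $\min\{\Tmax,1/(2W^*)\}$.

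If $G(t_1)=\gamma s$ for some $t_1$, then with probability $0.995$ we have $t_1W^*\ge1/2$, and so $T\le t_1$. If there is no such $t_1$, then $G<\gamma s$ everywhere. In both cases $G(T)\le\gamma s$.

Let $\beta>0$ be a sufficiently small constant. If $G(t_0)=\beta\gamma s$ for some $t_0$, then \eqref{eq:up} gives $t_0W^*<1$ with probability $0.995$. In that case either $T=\Tmax$, or $T>t_0/4$ and $G(T)\ge4^{-p}\beta\gamma s$. If there is no such $t_0$, then $x'$ has $G(1)<\beta\gamma s$ nonzero entries. With probability $1-r\beta\ge0.995$ none is sampled, and $T=\Tmax$.

Set $\eta=4^{-p}\beta\gamma/2$. Changing $\eta s$ coordinates changes $G(T)$ by at most $\eta s\le\gamma s$, which proves \eqref{eq:T}. If $T=\Tmax$ then $T^pF_p(x)\ge s$, as $F_p(x)\ge1$. Otherwise $T^pF_p(x)\ge\Gamma_p(Tx)\ge\eta s$.
\end{proof}

\section{Maintaining the estimate}\label{sec:maint}

\subsection{A sampled form of $\Phi$}

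Fix $Y$, $Z$ and a power of two $T$. Write $u(t)=\psi(tY)/s$ and $v(t)=\psi(tZ)/s$. On $\mathcal E\cap\mathcal F$, expanding the logarithms and applying \eqref{eq:id} to $Y$ gives
\begin{equation}\label{eq:series}
\Phi=K_p\|Y\|_p^p-s\int_T^\infty u\,d\mu+\sum_{k\ge2}\frac sk\int_0^Tu^k\,d\mu+\kappa\sum_{k\ge1}\frac sk\int_T^{2T}v^k\,d\mu .
\end{equation}

We sample each integral at a single point. Let $j\in\Z$ have a distribution $q_j=\Theta(1/(1+j^2))$; concretely, $j$ is a random sign times $\lfloor1/U\rfloor-1$, with $U$ uniform in $(0,1)$. Let $\xi$ be uniform in $[1,2)$. For $\rho>0$ and $f\ge0$ define
\[I_\rho[f]=\frac{f(t)\,t^{-p}}{\xi\,q_j},\qquad\text{where }t=\rho2^j\xi .\]
Then $\E I_\rho[f]=\int_0^\infty f\,d\mu$. Moreover, with $p_0=\min\{p,2-p\}/2>0$,
\begin{equation}\label{eq:I}
f(t)\le A\min\{1,(t/\rho)^2\}\ \text{ for all }t\quad\Longrightarrow\quad I_\rho[f]\le CA\rho^{-p}2^{-p_0|j|}.
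\end{equation}

Let $k^*=\lceil\log s\rceil$, and let $n_k=\lceil s2^{1-k}\rceil$ for $1\le k\le k^*$. There is one \emph{tuple} for each $g\in\{0,\dots,s-1\}$, of order $k_g=\max\{k\le k^*:g<n_k\}$. Its members are the buckets $b_l(g)=\alpha_lg+\beta_l$ for $l\le k_g$, where all $\alpha_l,\beta_l\in\F_s$ are independent and uniform. Each tuple also gets a pair $(j,\xi)$, pairwise independently across tuples. Thus the members of one tuple are independent and uniform, and different tuples are pairwise independent. Note that $\sum_gk_g^4=O(s)$.

For a tuple with members $b_1,b_2,\dots$, put $P_k(t)=\prod_{l\le k}a(tY_{b_l})$ and $Q_k(t)=\prod_{l\le k}a(tZ_{b_l})$. Let $\nu$ be $\min\{|Y_{b_1}|,|Y_{b_2}|\}$ rounded down to a power of two. Define
\begin{align*}
X_{g,1}&=-I_T[P_1\one_{[T,\infty)}]+\kappa I_T[Q_1\one_{[T,2T)}],\\
X_{g,k}&=I_{1/\nu}[P_k\one_{(0,T)}]+\kappa I_T[Q_k\one_{[T,2T)}]\qquad(2\le k\le k_g).
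\end{align*}
If the minimum is $0$, we set $\nu=0$ and omit the term $I_{1/\nu}$. The \emph{contribution} of tuple $g$ is $\sum_{k\le k_g}\frac{s}{kn_k}X_{g,k}$. Let $\Psi$ be $K_p\|Y\|_p^p$ plus the sum of all contributions.

\begin{lemma}\label{lem:sample}
If $\Gamma_2(TY),\Gamma_2(TZ)\le s/100$, then with probability at least $0.99$ over the tuples,
\[|\Psi-\Phi|=O\big((\|Y\|_p^p+sT^{-p})/\sqrt s\big).\]
\end{lemma}
\begin{proof}
Write $H=\|Y\|_p^p+sT^{-p}$. Average first over $(j,\xi)$ and then over the members. This shows that $\E\Psi$ is \eqref{eq:series} with both series cut off at $k^*$. Since $u,v\le1/50$ on the ranges of integration in the series, the omitted terms total $O(H/s)$.

Put $A_b=2\min\{1,(TY_b)^2\}$ and $B_b=2\min\{1,(TZ_b)^2\}$. The averages of $A_b^2$ and of $B_b^2$ are at most $1/25$. By \eqref{eq:cap}, for $k\ge2$ and $t<T$,
\[P_k(t)\le4\min\{1,(t\nu)^2\}\prod_{l=3}^kA_{b_l}.\]
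Also $Q_k(t)\le\prod_{l\le k}B_{b_l}$ for $t<2T$. Hence \eqref{eq:I} gives $|X_{g,1}|\le C2^{-p_0|j|}T^{-p}$ and
\begin{equation}\label{eq:X}
|X_{g,k}|\le C2^{-p_0|j|}\Big(\nu^p\prod_{l=3}^kA_{b_l}+T^{-p}\prod_{l=1}^kB_{b_l}\Big)\qquad(k\ge2).
\end{equation}
The reason for using the smaller of two counters is that
\[\E\nu^{2p}\le\E|Y_{b_1}|^p|Y_{b_2}|^p=(\|Y\|_p^p/s)^2 .\]
Consequently $\E X_{g,k}^2=O(25^{-k}(H/s)^2)$ for every $k$. By pairwise independence, $\frac s{kn_k}\sum_{g<n_k}X_{g,k}$ has standard deviation $O((\sqrt2/5)^kH/\sqrt s)$. Sum the standard deviations over $k$ and apply Chebyshev's inequality.
\end{proof}

\subsection{Worst-case updates}

With probability $1-k^*/s$ all $\alpha_l$ are nonzero, and the algorithm fails otherwise. For each bucket $b$ we precompute the set of $l$ such that $b=b_l(g)$ for some $g<n_l$. It is stored as a bit string ending at its largest element. These strings have total length at most $\sum_l l\,n_l=O(s)$. Given $l$, we recover $g$ as $(b-\beta_l)/\alpha_l$, using a stored inverse of $\alpha_l$.

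The contribution of tuple $g$ is evaluated, with rounding, in $O(k_g)$ time (Lemma~\ref{lem:impl}). So we can list and evaluate the tuples that contain $b$ in time $O(\cost(b))$, where
\[\cost(b)=1+\sum_gk_g\cdot|\{l\le k_g:b_l(g)=b\}| .\]
A tuple containing $b$ more than once is handled at its first occurrence only. For a set $B$ of buckets let $\cost(B)=\sum_{b\in B}\cost(b)$. The cost of all buckets together is always $O(s)$.

An \emph{instance} is started with a fixed value of $T$. It keeps shadow copies of $Y$ and $Z$, and an accumulator holding the sum of the rounded contributions computed from the shadows. To \emph{refresh} a bucket $b$, it reads the current $Y_b,Z_b$, subtracts the contributions of the tuples containing $b$, overwrites the two shadow entries, and adds the new contributions. The accumulator uses exact fixed-point arithmetic, so rounding errors do not build up.

Buckets are divided into blocks of $\lceil\log s\rceil$, and each block has a bitmap of its dirty buckets. A stream update marks its bucket dirty and appends the block to a first-in first-out queue, unless the block is already there. A \emph{worker} repeatedly pops a block, moves its bitmap into a private register, and refreshes the buckets listed there. The queue and bitmaps take $O(s)$ bits. The worker runs for $C_0$ steps after each update, where $C_0$ is a large constant.

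Let $L=\lfloor\eta s/2\rfloor$. An instance spends its first $\lfloor L/2\rfloor$ updates on setup, doing $O(1)$ work per update and ignoring their contents. During setup it zeroes the shadows and the accumulator, marks all buckets dirty and queues all blocks. The worker then starts. Call a bucket \emph{pending} if it is dirty or is unfinished in the worker's register. When no bucket is pending, the shadows equal $Y$ and $Z$.

\begin{lemma}\label{lem:queue}
Fix $S$ and a query time at which the instance has seen at least $L$ updates. With probability at least $0.99$ over the tuples, no bucket is pending at that time.
\end{lemma}
\begin{proof}
Let $B_r$ be the set of buckets touched by the last $2^r$ updates. It does not depend on the tuples. By pairwise independence, $\cost(B_r)$ has mean $O(2^r)$ and variance at most $\sum_gk_g^4|B_r|/s=O(2^r)$. For a large constant $A$, Chebyshev's inequality and a union bound give, with probability $1-\sum_rO(A^{-2}2^{-r})\ge0.995$,
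\[\cost(B_r)\le A2^r\quad\text{for all }r\ge0 .\]
Assume this, and that all $\alpha_l\ne0$.

Consider any moment after setup. Suppose that a set $B$ contains all buckets pending at that moment and all buckets touched from then until the query. The worker first finishes its register. It then pops each block that was queued at that moment once, before any later entry. This takes $O(\cost(B))$ steps. Afterwards, every pending bucket has been touched since that moment.

Let $\tau_r$ be the moment just before the last $2^r$ updates, and let $r_0$ be largest with $2^{r_0+1}\le L/2$. We claim, for $r=r_0,\dots,0$, that all buckets pending at $\tau_r$ lie in $B_{r+1}$.

For $r=r_0$, apply the previous observation at $\tau_{r_0+1}$ with $B$ the set of all buckets. The worker gets $C_02^{r_0}=\Omega(C_0s)$ steps before $\tau_{r_0}$, which is enough. To pass from $r$ to $r-1$, apply it at $\tau_r$ with $B=B_{r+1}$. The worker needs $O(A2^{r+1})$ steps and gets $C_02^{r-1}$.

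Once the last update has been marked, all pending buckets therefore lie in $B_1$. The last $C_0$ steps clear them.
\end{proof}

\section{The final algorithm: putting it all together}\label{sec:final}

The algorithm maintains $Y=Sx$, $Z=Sz$, the $O(1)$ counters of Lemma~\ref{lem:scale}, and the sum of the rounded values $|Y_b|^p$. Every $L$ updates it computes $T$ from Lemma~\ref{lem:scale} and starts a new instance with this $T$. An instance is discarded after $2L$ updates and its memory is reused, so two are alive at a time. Preprocessing simulates $L$ empty updates, so there is always an instance whose age lies in $[L,2L)$. A query combines that instance's accumulator with the maintained sum to form $\Psi$, and returns $\Psi/K_p$.

\begin{theorem}\label{thm:main}
Fix $0<p<2$. For every $0<\eps<1/2$, there is a turnstile streaming algorithm that outputs $(1\pm\eps)F_p$ with probability at least $2/3$ and uses
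\[O(\eps^{-2}\log(2+\eps^2mM)+\log\log n)\]
bits of space. Its worst-case update time and worst-case reporting time are both $O(1)$.
\end{theorem}
\begin{proof}
\emph{Correctness.} If $x=0$ and no bucket is pending, the output is exactly $0$. Suppose $x\ne0$. The instance was started fewer than $2L\le\eta s$ updates ago. By Lemma~\ref{lem:scale}, its $T$ satisfies \eqref{eq:T} and $sT^{-p}=O(F_p)$ with probability $0.99$. This $T$ is independent of $S$, of the multipliers defining $z$, and of the tuples.

Theorems~\ref{thm:low} and~\ref{thm:high} then give $\Phi=K_pF_p\pm O(F_p/\sqrt s)$. By Lemma~\ref{lem:signs}, $\|Y\|_p^p=O(F_p)$ with probability $0.99$, so Lemma~\ref{lem:sample} gives $\Psi=\Phi\pm O(F_p/\sqrt s)$. By Lemmas~\ref{lem:queue} and~\ref{lem:impl}, the stored value is $\Psi\pm O(F_p/s)$. Our choice of $s$ makes the relative error at most $\eps$.

\emph{Space.} Put $\mathcal B=s\log(2+mM/s)$. Since $w=O(\log s+\log(2+mM/s))$, the $O(\sqrt s\,w)$ bits for hash functions, tables and single counters are $O(\mathcal B)$. So are the queues and the incidence strings. Universe reduction adds $O(\log\log n)$ bits.

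For the arrays, let $H_b$ be the sum of $2^{J_i}|v|$ over all updates $(i,v)$ sent to bucket $b$. It bounds $|Y_b|$, $|Z_b|$ and their shadows at all times. With $q=p/2<1$, subadditivity and $\E2^{qJ_i}=O(1)$ give $\E\sum_bH_b^q=O(mM)$. So $\sum_bH_b^q=O(mM)$ with probability $0.99$, and then by concavity
\[\sum_b\log(2+H_b)\le O(s)+\frac sq\log\Big(1+\frac1s\sum_bH_b^q\Big)=O(\mathcal B).\]
If $mM\ge s^2$, then $sw=O(\mathcal B)$, and we give every counter and incidence string a fixed field of $O(w)$ bits. Otherwise $w=O(\log s)$, and we store them using Lemma~\ref{lem:vla}. The algorithm fails rather than exceed its space budget.

\emph{Time.} An update evaluates $O(1)$ hash functions, changes $O(1)$ counters, and runs two instances for $O(1)$ steps each. A query performs $O(1)$ arithmetic operations.

All the failure probabilities above sum to less than $1/3$.
\end{proof}

\begin{theorem}\label{thm:lb}
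Fix $p>0$. If $0<\eps<1/2$ and $\min\{n,m\}\ge\eps^{-2}$, then every one-pass turnstile algorithm that outputs $(1\pm\eps)F_p$ with probability $2/3$ uses $\Omega(\eps^{-2}\log(2+\eps^2mM))$ bits.
\end{theorem}

The proof is in Section~\ref{sec:lb}. Together with the $\Omega(\log\log n)$ bound of \cite{KNW}, it shows that the space in Theorem~\ref{thm:main} is optimal throughout this range. Taking medians reduces the failure probability to $\delta$ and multiplies all three resources by $O(\log(1/\delta))$. We do not claim that the resulting dependence of the time on $\delta$ is optimal.

\appendix
\section{Appendix}

\subsection{Hashing and finite precision}

\begin{lemma}\label{lem:impl}
Using $O(\sqrt s\,w+\log\log n)$ bits, and at the cost of failure probability $0.02$, the following can be implemented.
\begin{enumerate}
\item Each hashed random variable above is evaluated in $O(1)$ time, and every counter has $O(w)$ bits.
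\item The value $|Y_b|^p$ is evaluated in $O(1)$ time with relative error $1/s$. The contribution of tuple $g$ is evaluated in $O(k_g)$ time with additive error $s^{-2}(T^{-p}+\|Y\|_p^p)$.
\end{enumerate}
Once the seeds are fixed, each rounded value is an $O(w)$-bit fixed-point number determined by $T$, $g$ and the counters read. It is zero when those counters are zero.
\end{lemma}
\begin{proof}
\emph{Universe.} As in \cite{FKS,KNW}, reduce indices modulo a random prime of $O(\log m+\log\log n)$ bits, and then hash pairwise independently to a range of size $O(m^2)$. With probability $0.99$ this is injective on the indices in the stream. So we may assume $n=O(m^2)$.

\emph{Elementary functions.} The leading bit of a word can be found in $O(1)$ time \cite{FW}. Fix any constant $c$. At $O(\sqrt s)$ evenly spaced points, tabulate the Taylor polynomials of degree $O(c)$ of $\cos$ on $[0,2\pi]$, of $\log$ on $[1,2]$, and of $2^\theta$ on $[0,1]$. For $O(w)$-bit arguments, we can then evaluate cosines and logarithms with absolute error $s^{-c}$, and $p$th powers with relative error $O(s^{-c})$, in $O(1)$ time.

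\emph{Random variables.} Every hashed variable is a function of $O(1)$ uniform reals $U\in(0,1)$. For $J_i$ we take $\lfloor\Lambda(U)\rfloor$, where $\Lambda(U)\ge0$ is the computed approximation to $p^{-1}\log(1/U)$, with additive error at most $1/s$. For $U<2^{-c_1w}$, with $c_1$ a large constant, we define $\Lambda$ to be exact. Then $\Pr[J_i\ge j]=(1\pm O(1/s))2^{-pj}$, and taking differences gives \eqref{eq:J}.

For each family of reals choose a random polynomial $H$ of degree at most $3$ over $\F_P$, where $P=2^{\Theta(w)}$ is prime. Let $\zeta_i$ be independent uniform reals in $[0,1)$, used only in the analysis. The numbers $U_i=(H(i)+\zeta_i)/P$ are exactly uniform and $4$-wise independent, so the body of the paper applies to them. The algorithm uses $H(i)/P$ in their place.

Only $O(m+s^{3/2})$ of these reals matter, so with probability $0.995$ all exceed $2^{1-c_1w}$. The algorithm fails if it meets one below $2^{-c_1w}$. Thus $J_i=O(w)$, which bounds the counters. Apart from $\xi$, each variable is a step function with $2^{O(w)}$ steps on $[2^{-c_1w},1)$. For $P$ large enough, with probability $0.995$ the algorithm obtains the ideal values of all these variables. It always obtains $\xi$ to within $1/P$. There are $O(\sqrt s)$ polynomials and affine maps, each taking $O(w)$ bits.

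\emph{Contributions.} We have $2^{-O(w)}\le T\le\Tmax=s^{O(1)}$ and $\nu^p\le\|Y\|_p^p$. The weights $s/(kn_k)$ and the products in \eqref{eq:X} are $O(s)$. So if $|j|>c_2\log s$, for a large constant $c_2$, we may round the contribution to zero.

Otherwise, the indicator functions depend only on $j$, because $T$ and $\nu$ are powers of two. Each phase $tY_b$ or $tZ_b$ is at most $2^{O(w)}$ in magnitude. For $P$ large enough it can be reduced modulo $2\pi$ with error $s^{-c}$. Each weight $t^{-p}/(\xi q_j)$ is at most $s^{O(1)}\rho^{-p}$, with the exponent independent of $c$. Taking $c$ large therefore gives the stated error. Running products yield all $X_{g,k}$ in $O(k_g)$ time, and we evaluate $a(0)$ as exactly $0$.
\end{proof}

\subsection{Compact counters}

Variable-length arrays are due to Blandford and Blelloch \cite{BB}, and were used for streaming in \cite{KNW0}. We need only the following simple version, in which memory is never reclaimed.

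\begin{lemma}\label{lem:vla}
Consider an array of $s$ strings, each of $O(\log s)$ bits. Suppose that the sum over all positions of the greatest length ever stored there is at most $B$, where $B\ge s$. The array can be kept in $O(B)$ bits, with reads and writes in $O(1)$ worst-case time.
\end{lemma}
\begin{proof}
Let $k=\lceil\log\log s\rceil$. A position becomes \emph{long} once it has held more than $k^2$ bits. Each long position has its own record. Each group of $k$ consecutive positions also has a record, consisting of self-delimiting codes for its short strings and $O(k)$-bit pointers for its long ones. A group record has $O(k^3)$ bits, so lookup tables of size $2^{O(k^3)}=s^{o(1)}$ can read or modify any of its entries.

Each run of $\Theta(\log^4s)$ positions, made of whole groups, has its own address space. Records occupy slots whose sizes are powers of two. A record that outgrows its slot moves to a new slot at the end of the used space. The total space ever allocated is $O(B)$. One address space has $O(\log^5s)$ bits, so local addresses and lengths take $O(k)$ bits. The pointers to the group records thus take $O(s)$ bits in all.

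An address space is divided into pages of $\Theta(\log^3s)$ bits, drawn from a common pool when needed. Its fixed page table and its one partly used page cost $O(\log^3s)$ bits, which is $O(s)$ in total. An operation touches $O(1)$ records, each lying in $O(1)$ words.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lb}}\label{sec:lb}

As in \cite{KNW}, we stack independent instances at geometrically increasing scales. To avoid needing more coordinates, we place them all on the same coordinates and decode from noisy inner products, in the spirit of \cite{DN}.

Let $\delta=10^{-4}$. Running $O(1)$ copies, we may assume that the failure probability is at most $\delta$. All coins may be public. Choose a large integer constant $B$, then a small constant $c>0$, and put
\[d=\max\{1,\lfloor c\eps^{-2}\rfloor\},\qquad K=\big\lfloor\log_B(M\lfloor m/(2d)\rfloor)\big\rfloor .\]
Unless the claimed bound is $O(1)$, we have $K\ge1$ and $Kd=\Omega(\eps^{-2}\log(2+\eps^2mM))$.

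Alice has independent uniform vectors $u_0,\dots,u_{K-1}\in\{\pm1\}^d$. She inserts $\sum_kB^ku_k$, using at most $m/2$ updates, and sends the memory state $\Pi$. Bob knows $k$ and $u_{>k}$; write $u=u_k$. For any $y\in\{\pm1\}^d$, he can use at most $m/2$ updates to remove the higher scales and add $B^ky$. After rescaling, he obtains an estimate $A(y)$ of $\|u+\nu+y\|_p^p$. Here $\nu$ comes from the lower scales, and $\|\nu\|_\infty\le1/(B-1)$.

Let $g(y)\in\{\pm1\}$ be the sign of $A(y)-A(-y)$. We claim that, for uniform $y$,
\begin{equation}\label{eq:corr}
\E[g(y)\ip{y,u}]\ge\sqrt d/2 .
\end{equation}
If $d=1$ and $B$ is large, then $g(y)=yu$ whenever both estimates are correct, and \eqref{eq:corr} follows. Otherwise $\eps\sqrt d\le\sqrt c$. We have
\[2^{-p}\big(\|u+\nu+y\|_p^p-\|u+\nu-y\|_p^p\big)=\ip{y,u+\Delta},\]
where $\Delta_i=2^{-p}(|u_i+\nu_i+1|^p-|u_i+\nu_i-1|^p)-u_i$. For large $B$, $|\Delta_i|\le\delta$. When both estimates are correct, $2^{-p}(A(y)-A(-y))$ differs from $\ip{y,u+\Delta}$ by $O(\eps d)\le\delta\sqrt d$. In that case
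\[g(y)\ip{y,u}\ge|\ip{y,u}|-2|\ip{y,\Delta}|-2\delta\sqrt d .\]
The second and fourth moments give $\E|\ip{y,u}|\ge\sqrt{d/3}$, and $\E|\ip{y,\Delta}|\le\delta\sqrt d$. By Cauchy--Schwarz, failures cost at most $2\sqrt{2\delta d}$ in expectation. This proves \eqref{eq:corr}.

Bob computes $\hat g=\E_y[g(y)y]\in\R^d$. Bessel's inequality gives $\|\hat g\|_2\le1$, and \eqref{eq:corr} says that $\E\ip{\hat g,u}\ge\sqrt d/2$. For an independent uniform $u'$ we have $\E e^{\lambda\ip{\hat g,u'}}\le e^{\lambda^2/2}$. The variational formula for relative entropy therefore gives, in nats,
\[\lambda\,\E\ip{\hat g,u}\le I(u;\hat g)+\lambda^2/2 .\]
Taking $\lambda=\sqrt d/2$ yields $I(u;\hat g)\ge d/8$. The vector $\hat g$ is a function of $\Pi$, $u_{>k}$ and the coins, and $u_k$ is independent of the latter two. Hence $I(u_k;\Pi\mid u_{>k},\text{coins})\ge d/8$. Summing over $k$ by the chain rule, $\Pi$ has entropy at least $Kd/8$. \qed

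\end{document}
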